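\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\na{\nabla}
\def\pa{\partial}
\def\ve{\varepsilon}
\def\Om{\Omega}
\def\om{\omega}
\def\R{{\bf R}}
\def\cH{\mathcal H}
\def\cY{\mathcal Y}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\lin{{\rm lin}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Tidal capture of self-gravitating incompressible liquid bodies with free surface boundary.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that tidal capture occurs for the free boundary Euler--Poisson equations in three dimensions. Two inviscid liquid bodies, one of them light and compact, arrive from infinity as round balls with positive orbital energy. Below an explicit energy threshold, the tides raised in the first passage bind them, and they return. For suitable energies they return a large number of times, the size of the orbit shrinks like the inverse square of the number of passages, and both free surfaces stay smooth. The proof rests on a cubic energy estimate, which also shows that an irrotational perturbation of size $\ve$ of a single liquid ball lives for a time of order $\ve^{-2}$.
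\end{abstract}

\section{Introduction.}

Consider two liquid bodies of constant densities $D_1,D_2$ which fill disjoint bounded domains $\Om_t^1,\Om_t^2\subset\R^3$. Their velocity $v$ and pressure $p$ obey
\begin{equation}\label{euler}
(\pa_t+v\cdot\na)v=-D_j^{-1}\na p-\na(\phi^1+\phi^2),\qquad \dv v=0,\qquad \curl v=0\quad\mbox{in }\Om_t^j,
\end{equation}
where $\phi^j(t,X)=-D_j\int_{\Om^j_t}|X-X'|^{-1}dX'$ is the Newtonian potential of body $j$. There is no surface tension and the surfaces are free:
\begin{equation}\label{bc}
p=0\mbox{ on }\pa\Om_t^j,\qquad \pa_t+v\cdot\na\mbox{ is tangent to }\textstyle\bigcup_t\{t\}\times\pa\Om_t^j .
\end{equation}
We choose units in which the first body has mass $1$ and the volume of the unit ball. The second has mass $\mu$ and the volume of a ball of radius $\varrho$. Let $x_1,x_2$ be the centers of mass and put
\[
x=x_2-x_1,\quad r=|x|,\quad M=1+\mu,\quad E=\tfrac12|\dot x|^2-M/r,\quad J=x\times\dot x .
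\]
For point masses the orbital energy $E$ is constant, and if $E>0$ they meet once and separate for ever. Liquid bodies raise tides on each other at the expense of the orbit. The problem of tidal capture is to decide whether this can bring back two bodies which arrive with $E>0$, although nothing in the equations dissipates energy.

Fix $q>1$. An {\it encounter} with energy $\mu e>0$ and initial distance $r_0$ is a smooth solution of \eqref{euler}--\eqref{bc} which at some time $t_0$ consists of two round balls in rigid translation, with
\begin{equation}\label{data}
r=r_0,\qquad \dot r<0,\qquad E=\mu e,\qquad |J|=\sqrt{2q}.
\end{equation}
We allow $r_0=\infty$. This means that as $t\to-\infty$ we have $r\to\infty$, $E\to\mu e$ and $|J|\to\sqrt{2q}$, and that each body, seen from its center of mass, converges in $C^\infty$ to a ball at rest. We write $t_1<t_2<\dots$ for the times of the local minima of $r$.

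For small $\mu$ the passage follows the Kepler parabola with least distance $q$,
\[
\Gamma(s)=q\,(1-\xi^2,2\xi,0),\qquad s=\sqrt{2q^3}\,(\xi+\xi^3/3).
\]
Let $P_l$ be the Legendre polynomials and $\hat X=X/|X|$. For $l\ge2$ define
\begin{equation}\label{kappa}
\om_l^2=\frac{2l(l-1)}{2l+1},\qquad
\kappa_l=\frac{3l}{2l+1}\iint\cos\om_l(s-s')\,\frac{P_l\big(\hat\Gamma(s)\cdot\hat\Gamma(s')\big)}{|\Gamma(s)|^{l+1}|\Gamma(s')|^{l+1}}\,ds\,ds',
\end{equation}
and let $e_*=\frac12\sum_{l\ge2}\kappa_l$. Our main result is the following.

\begin{theorem}\label{main}
For every $q>1$ we have $0<e_*<\infty$. In each statement below, $\mu$ is sufficiently small in terms of $q$ and $e$ (or $q$, $I$ and $\beta$), while $0<\varrho\le\mu^2$ and $1/\mu\le r_0\le\infty$ are arbitrary.
\begin{enumerate}
\item[(a)] If $0<e<e_*$, there is an encounter with energy $\mu e$ in which the bodies return. It is smooth beyond $t_2$, and as $\mu\to0$
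\[
t_2-t_1=\frac{2\pi+o(1)}{[2\mu(e_*-e)]^{3/2}},\qquad \max_{[t_1,t_2]}r=\frac{1+o(1)}{\mu(e_*-e)} .
\]
\item[(b)] If $e>e_*$, there is an encounter with energy $\mu e$ which is smooth up to time $t_1+c\mu^{-2}$. After $t_1$ the distance increases, and $E=\mu(e-e_*+o(1))>0$ once $r\ge1/\mu$.
\item[(c)] Let $I\subset(0,e_*)$ be a closed interval of positive length, let $0<\beta<3/8$ and $N=\lfloor\mu^{-\beta}\rfloor$. For some $e\in I$ there is an encounter with energy $\mu e$ which is smooth beyond $t_{N+1}$ and satisfies
\[
\frac{c}{\mu n^2}\le\max_{[t_n,t_{n+1}]}r\le\frac{C}{\mu n^2},\qquad 1\le n\le N .
\]
\end{enumerate}
The constants $c,C>0$ do not depend on $\mu,\varrho,r_0$. In all cases $r(t_n)=q+o(1)$, both bodies stay nearly round, and the outward normal derivative of $p$ is negative on both surfaces.
\end{theorem}

For finite $r_0$ the encounter is the unique solution with the data \eqref{data}. For $r_0=\infty$ we prove existence only.

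The first passage leaves the large body oscillating with amplitude of order $\mu$, and the companion comes back after a time of order $\mu^{-3/2}$. The usual energy estimates control such an oscillation only for a time $\mu^{-1}$. We therefore need a long-time theorem for a single body. In it the surface is $\{(1+h(y))y:|y|=1\}$, and $\psi(y)$ is the velocity potential on the surface.

\begin{theorem}\label{life}
Let $k$ be a sufficiently large integer. Consider one irrotational body of mass $1$ and volume $4\pi/3$, with center of mass at rest at the origin. If its initial data are smooth and $\|h\|_{H^{k+1/2}}+\|\psi\|_{H^{k+1/2}}\le\ve$ with $\ve$ small, then the solution is smooth for $|t|\le c\ve^{-2}$, and $\|h\|_{H^k}+\|\psi\|_{H^k}\le C\ve$ there.
\end{theorem}

Theorem \ref{main} has two limitations. The companion is light and compact. For comparable masses, an oscillation of amplitude $\ve$ would give a return time of order $\ve^{-3}$, which Theorem \ref{life} does not reach. Also, we follow the bodies for finitely many revolutions, and we do not claim that they stay bound, or smooth, for all time.

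\subsection{Background.}

Local well-posedness for irrotational water waves is due to Wu \cite{Wu}; see also Lannes \cite{La}. For a bounded liquid, Christodoulou and Lindblad \cite{CL} proved {\it a priori} estimates, and Lindblad \cite{Li} and Coutand and Shkoller \cite{CS} proved existence. Lindblad and Nordgren \cite{LN}, whose paper is our starting point, included self-gravitation and obtained estimates on a short time interval in two dimensions. Bieri, Miao, Shahshahani and Wu \cite{BMSW} reached the time $\ve^{-2}$ near the self-gravitating disc, by methods of complex analysis. Theorem \ref{life} is the three-dimensional counterpart of their result. Long lifespans for periodic waves over a flat two-dimensional surface were obtained by Zheng \cite{Zh}.

Tidal capture of a compact object by a star was proposed by Fabian, Pringle and Rees \cite{FPR} as an origin of close binaries. Press and Teukolsky \cite{PT} computed the energy lost in one passage by linear theory, and $e_*$ is their quantity for a homogeneous liquid. The exchange of energy over many passages has been studied numerically and through iterated maps \cite{Ko,Ma,IP,VL}. Proposition \ref{return} below derives a map of this kind from the full equations.

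The mathematical study of the problem for \eqref{euler}--\eqref{bc} began with a linear analysis by Christodoulou and the nonlinear work of Miao and Shahshahani \cite{MS}. For two equal bodies, they showed that the solution is regular up to the first closest approach, and that the orbital energy can become negative before then. This leaves capture open, because energy stored in the tide can go back to the orbit as the bodies separate. To our knowledge, Theorem \ref{main} gives the first solutions, in any range of parameters, in which unbound bodies are shown to return.

We use several known ideas. The good unknown and the shape derivative are as in \cite{La}. Cubic terms are removed by correcting the energy, a quasilinear form of Shatah's normal form method \cite{Sh} which is used in \cite{HITW}; see \cite{De} for quasilinear normal forms on spheres. The nested intervals of section \ref{many} are in the tradition of the study of nearly parabolic orbits in the three-body problem \cite{Mo}.

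\section{Preliminaries.}

Sections 2--4 concern one body, of mass $1$ and volume $4\pi/3$, in an external field. For functions on the unit sphere, $\na$, $\dv$ and $\Delta$ refer to the round metric. We write $a\lesssim b$ for $a\le Cb$.

\subsection{Change of variables.}

We work in the non-rotating frame which follows the center of mass. Let $F(t,X)$ be the potential of the external and inertial forces. It is smooth on a ball $|X|\le1+d$ containing the body, and $\int_{\Om_t}\na F\,dX=0$.

Write $v=\na\Phi$, let the surface be $\{(1+h(y))y\}$, and put $\psi(y)=\Phi((1+h)y)$ and $u=(h,\psi)$. Define the Dirichlet--Neumann operator by $G(h)\psi\,dy=\pa_n\Phi\,dS$. On the surface we have $v=By+(1+h)V$, where
\[
B=\frac{G(h)\psi+\na\psi\cdot\na h}{(1+h)^2+|\na h|^2},\qquad V=\frac{\na\psi-B\na h}{(1+h)^2}.
\]
Let $\phi$ be the potential of the body itself and $\phi_h(y)=\phi((1+h)y)$. By Bernoulli's law the equations of motion are equivalent to
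\begin{equation}\label{system}
\pa_tu=\cY(u)-\big(0,\,F(t,(1+h)y)+c(t)\big),
\end{equation}
where
\begin{align*}
\cY_1&=(1+h)^{-2}G(h)\psi=B-V\cdot\na h,\\
\cY_2&=\tfrac12B^2+\tfrac12(1+h)^2|V|^2-V\cdot\na\psi-\phi_h-1 .
\end{align*}
We choose $c(t)$ so that $\int\psi\,dy=0$. The map $\cY$ commutes with rotations, and $\cY(0)=0$. The volume, the center of mass and the momentum give the constraints
\begin{equation}\label{constraints}
\int\big[(1+h)^3-1\big]dy=0,\qquad\int(1+h)^4y\,dy=0,\qquad\int(1+h)\,y\,G(h)\psi\,dy=0 .
\end{equation}
They are preserved in time, because the total force on the body vanishes.

\subsection{Derivatives and norms.}

Let $Z_1,Z_2,Z_3$ be the rotation fields, so that $\Delta=\sum Z_i^2$. For a word $\alpha$ in the letters $1,2,3$, let $Z^\alpha$ be the corresponding product. Put $\cH^s=H^s\times H^{s+1/2}$ and
\[
T=\begin{pmatrix}(1+h)^2&0\\-B&1\end{pmatrix},\qquad U=(TZ^\alpha u)_{|\alpha|=k}.
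\]
We measure the solution and the external field by
\[
\ve(t)=\|u\|_{H^k\times H^k}+\|U\|_{\cH^0},\qquad |F|_k(t)=\|F(t)\|_{C^{k+2}}+\|\pa_tF(t)\|_{C^{k+2}}.
\]
Let $\Pi$ be the projection onto the spherical harmonics of degree $l\ge2$. Expanding \eqref{constraints} shows that $u-\Pi u$ is a quadratic expression in $u$, of finite rank, plus $O(\ve^3)$. Since $\sum_{|\alpha|=k}\|Z^\alpha u\|_{L^2}^2=\|(-\Delta)^{k/2}u\|_{L^2}^2$, it follows that $\ve$ is comparable to $\|U\|_{\cH^0}$ when $\ve$ is small.

\subsection{Free oscillations.}

Let $\Lambda=G(0)$, which multiplies harmonics of degree $l$ by $l$. Lemma \ref{linear} below gives
\[
L=\cY'(0)=\begin{pmatrix}0&\Lambda\\-\frac{2(\Lambda-1)}{2\Lambda+1}&0\end{pmatrix}.
\]
Thus $e^{tL}$ is a bounded group on $\Pi\cH^s$, whose frequencies are Kelvin's $\pm\om_l$. The next lemma expresses the absence of three-wave resonances.

\begin{lemma}\label{homological}
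Let $\cC$ be a bounded, rotation invariant cubic form on $\Pi\cH^s$. Then there is a bounded cubic form $\tilde\cC$ with $\tilde\cC'(u)Lu=\cC(u)$ for smooth $u$. Likewise, if $Q:\Pi\cH^s\to\Pi\cH^{s'}$ is a bounded quadratic map which commutes with rotations, there is a bounded quadratic map $\tilde Q$ with $\tilde Q'(u)Lu-L\tilde Q(u)=Q(u)$.
\end{lemma}

\begin{proof}
By the Clebsch--Gordan rule, three degrees $2\le i\le j\le l$ interact only if $l\le i+j$. The sequence $\om_l^2=l-\frac32+\frac3{4l+2}$ is increasing and $\om_2^2=\frac45$. Hence $\om_l^2-\om_i^2-\om_j^2<\frac32$, and
\[
(\om_i+\om_j)^2-\om_l^2\ge2\om_i\om_j-\tfrac32\ge\tfrac18\om_i\om_j .
\]
Dividing by $\om_i+\om_j+\om_l\le4\om_j$ gives $\om_i+\om_j-\om_l\ge\om_2/32>1/40$. It follows that $|\pm\om_i\pm\om_j\pm\om_l|>1/40$ for all choices of sign.

Choose a real $\vartheta\in L^1(\R)$ with $\int\vartheta(t)e^{{\rm i}\lambda t}dt=1/({\rm i}\lambda)$ for $|\lambda|\ge1/40$. This is possible because $1/({\rm i}\lambda)$, cut off near the origin, lies in $H^1(\R)$. Put
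\[
\tilde\cC(u)=\int\vartheta(t)\,\cC(e^{tL}u)\,dt,\qquad\tilde Q(u)=\int\vartheta(t)\,e^{-tL}Q(e^{tL}u)\,dt .
\]
These are bounded. The identities hold for finite sums of eigenvectors of $L$, and so for all smooth $u$.
\end{proof}

\subsection{Coefficients.}

Let $\Psi^m$ be the Fr\'echet space of pseudodifferential operators of order $m$ and type $(1,0)$ on the sphere, and fix a quantization $\Op$. We use the standard calculus \cite{Ta}, including the facts that symbols of $\Lambda$ are pseudodifferential and that inversion is smooth near the identity of $\Psi^0$.

By a {\it coefficient of order $m$} we mean a smooth map $\cA$ into $\Psi^m$, defined near the origin in the space of $C^\infty$ triples $(u,F,\pa_tF)$. We call it {\it small} if $\cA(0)=0$. For each seminorm of $\Psi^m$, continuity of the first two derivatives of $\cA$ gives an $s$ such that, in that seminorm,
\begin{equation}\label{taylor}
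\cA=\cA(0)+\cA^\lin(u)+O\big(\|u\|_{C^s}^2+|F|_s\big),\qquad \cA^\lin(u)=O(\|u\|_{C^s}),
\end{equation}
whenever $\|u\|_{C^s}+|F|_s$ is small. Here $\cA^\lin$ is linear. If $\cA$ depends only on $(u,F)$, then its time derivative along \eqref{system} is a small coefficient of the same order.

\section{Elliptic estimates.}

Here we collect the properties of $\cY$ on which the energy estimates depend.

\subsection{The operator $G$ and the potential $\phi$.}

Define the single layer operator
\[
S(h)\zeta(y)=\frac3{4\pi}\int\frac{\zeta(y')\,dy'}{|(1+h(y))y-(1+h(y'))y'|}.
\]

\begin{lemma}\label{elliptic}
{\rm(a)} For each integer $s\ge4$, the map $\cY$ is analytic from a neighborhood of $0$ in $H^s\times H^s$ into $H^{s-1}\times H^{s-1}$.

{\rm(b)} $G(h)$ and $S(h)$ are coefficients of orders $1$ and $-1$, and $S(0)=3(2\Lambda+1)^{-1}$. Up to a coefficient of order $0$, $G(h)$ equals $\Op(\lambda_h)$, where
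\[
\lambda_h(y,\xi)^2=\big((1+h)^2+|\na h|^2\big)|\xi|^2-(\na h\cdot\xi)^2 .
\]
\end{lemma}

\begin{proof}
Extend $h$ linearly to $\tilde h\in H^{s+1/2}$ on the unit ball, vanishing near the center, and pull back by $X\mapsto(1+\tilde h)X$. Laplace's equation becomes $\pa_i(g^{ij}\pa_j\Phi)=0$. The matrix $g^{ij}$ is analytic in $h$ with values in the algebra $H^{s-1/2}$, and is the identity at $h=0$. A Neumann series solves the Dirichlet problem in $H^{s+1/2}$. Since $G(h)\psi=y_ig^{ij}\pa_j\Phi$, the operator $G(h):H^s\to H^{s-1}$ is analytic in $h$.

For smooth $h$ it is classical that $G(h)\in\Psi^1$, with the length of $\xi$ in the induced metric, times the area element, as principal symbol \cite[Ch.~7, \S11 and Ch.~12, App.~C]{Ta}. This is $\lambda_h$. The construction factors the pulled-back Laplacian near the sphere, and it is smooth in $h$. Indeed, each term of the symbol is a smooth function of finitely many derivatives of $h$. The remainder after finitely many terms, together with its derivatives in $h$, is bounded by elliptic estimates which involve finitely many derivatives of $h$. Any one seminorm is controlled by finitely many terms and such a remainder.

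By the Kelvin transform the same statements hold for the positive exterior Dirichlet--Neumann operator $G^e(h)$, and $G^e(0)=\Lambda+1$. The function $\phi-|X|^2/2$ is harmonic inside the body, $\phi$ is harmonic outside, and $\na\phi$ is continuous. Matching the fluxes, and using the jump relation for $S$, we find
\[
\phi_h=(G+G^e)^{-1}\big[\tfrac12G\big((1+h)^2\big)-(1+h)^3\big],\qquad S=3(G+G^e)^{-1}.
\]
Since $G+G^e=2\Lambda+1$ at $h=0$, the remaining assertions follow.
\end{proof}

\subsection{The linearized equations.}

\begin{lemma}\label{linear}
We have
\[
P:=T\cY'(u)T^{-1}=\begin{pmatrix}-V\cdot\na+c_1&G\\S-c_2&-V\cdot\na\end{pmatrix},
\]
where $c_1,c_2$ are multiplications by functions. They are coefficients of order $0$, with $c_1(0)=0$ and $c_2(0)=1$.
\end{lemma}

\begin{proof}
Let $\delta u=(\delta h,\delta\psi)$ be a variation and $(\zeta,\chi)=T\delta u$. Then $\chi$ is the boundary value of $\delta\Phi$. For a fixed test function $\psi'$, with harmonic extension $\Phi'$ and radial derivative $B'$, we have $\int\psi'G\psi\,dy=\int_\Om\na\Phi\cdot\na\Phi'dX$. The variation of this is
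\[
\int\big[\psi'G\chi-B'\,\delta h\,G\psi+\zeta\,\na\Phi\cdot\na\Phi'\big]dy .
\]
On the surface $\na\Phi\cdot\na\Phi'=B'\cY_1+V\cdot\na\psi'$, so the terms with $B'$ cancel. Therefore $\delta(G\psi)=G\chi-\dv(V\zeta)$, which gives the first row.

For the second row, use $(1+h)^2V-\na\psi=-B\na h$ and $\cY_1=B-V\cdot\na h$ to get
\[
\delta\cY_2-B\,\delta\cY_1=-V\cdot\na\chi-\big[V\cdot\na B-(1+h)|V|^2\big]\delta h-\delta\phi_h .
\]
Finally $\delta\phi_h=(y\cdot\na_X\phi)\,\delta h-S\zeta$.
\end{proof}

\section{Energy estimates.}

The purpose of this section is the following estimate.

\begin{theorem}\label{energy}
There is $k_0$ such that the following holds for each $k\ge k_0$. Let $u$ be a smooth solution of \eqref{system}--\eqref{constraints} on $[t_0,t]$, on which $\ve+|F|_k$ is sufficiently small. Then
\[
\ve(t)\le C\ve(t_0)+C\int_{t_0}^t\big(\ve^3+|F|_k\big)\,ds .
\]
The smallness and the constant depend only on $k$ and $d$.
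\end{theorem}

Theorem \ref{life} follows by taking $F=0$ and using the local theory of Lemma \ref{local}.

\subsection{The differentiated system.}\label{diff}

Let $|\alpha|=k>10$. Since $\cY$ commutes with rotations, $Z^\alpha\cY(u)$ is the sum of the terms $d^j\cY(u)(Z^{\alpha_1}u,\dots,Z^{\alpha_j}u)$ over the partitions of $\alpha$ into subwords. At most one subword can be longer than $k-6$. We collect the terms in which there is such a subword, and note that $d^2\cY(u)(Z_iu,\cdot)=[Z_i,\cY'(u)]$. This gives
\begin{equation}\label{leibniz}
Z^\alpha\cY(u)=\cY'(u)Z^\alpha u+\sum_{1\le|\alpha'|\le5}\big(\ad_Z^{\alpha'}\cY'(u)\big)Z^{\alpha\setminus\alpha'}u+\cR_\alpha(u),
\end{equation}
where $\alpha'$ runs over subwords and $\ad_Z^{\alpha'}$ denotes iterated commutators. Every factor in $\cR_\alpha$ carries at most $k-6$ derivatives. By Lemma \ref{elliptic}(a) with $s=4$, $\cR_\alpha$ is analytic from $H^{k-2}\times H^{k-2}$ to $H^3\times H^3$ near $0$, and it vanishes to second order.

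Call a $2\times2$ matrix {\it harmless} if its entries are small coefficients of order $0$ and the lower left entry has order $-1$. We claim that $T$ times the middle sum in \eqref{leibniz} is a sum of harmless matrices applied to components of $U$.

By $\Delta=\sum Z_i^2$, the function $Z^{\alpha\setminus\alpha'}u$ is a sum of terms $WZ^{\alpha''}u$, where $|\alpha''|=k$ and $W\in\Psi^{-|\alpha'|}$ is a fixed scalar operator. So the matrices in question are
\[
\big(T(\ad_Z^{\alpha'}\cY')T^{-1}\big)\big(TWT^{-1}\big).
\]
The first factor has entries of order $1$, and it is small because $L$ commutes with rotations. The second factor is $W$ plus a matrix of order $-|\alpha'|-1$. This proves the claim when $|\alpha'|\ge2$. When $|\alpha'|=1$ the first factor is
\[
[Z_i,P]+[P,\Theta],\qquad\Theta=(Z_iT)T^{-1}=\begin{pmatrix}\theta_1&0\\\theta_2&0\end{pmatrix}.
\]
Its lower left entry is $[Z_i,P_{21}]+P_{21}\theta_1+P_{22}\theta_2-\theta_2P_{11}$. This has order $0$, because $P_{11}$ and $P_{22}$ have the same principal part. The claim follows.

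The external field contributes
\[
Z^\alpha\big[F(t,(1+h)y)\big]=(y\cdot\na_XF)Z^\alpha h+O_{H^1}(|F|_k).
\]
We combine the first term with $c_2$ and the lower left entry of $(\pa_tT)T^{-1}$, by setting
\[
a=c_2+(1+h)^{-2}\big(\pa_tB+y\cdot\na_XF\big)=1+O(\ve+|F|_k).
\]
By the radial component of Euler's equation, $a$ is a positive multiple of $-y\cdot\na_Xp$. In particular the normal derivative of $p$ is negative.

Let $g$ and $\gamma$ be the functions of $\Lambda$ which equal $\Lambda$ and $1-S(0)$ on degrees $l\ge2$, and equal $1$ on degrees $l\le1$. Put
\[
\tilde G=G+(g-\Lambda),\qquad\tilde a=a-S+\big(\gamma-1+S(0)\big).
\]
The added terms involve only $(1-\Pi)U$, which is quadratic in $u$ by \eqref{constraints}. Writing $U=(\zeta,\chi)$, we have arrived at
\begin{equation}\label{Usystem}
(\pa_t+V\cdot\na)\begin{pmatrix}\zeta\\\chi\end{pmatrix}=\begin{pmatrix}\tilde G\chi\\-\tilde a\zeta\end{pmatrix}+\cB_0U+\cR(u,u)+O_{\cH^0}(\ve^3+|F|_k).
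\end{equation}
Here $\cB_0$ is made of harmless blocks, and $\cR$ is a bounded bilinear map $\cH^{k-2}\times\cH^{k-2}\to\cH^2$.

The entries of $\cB_0$ are integer combinations of a finite list of coefficients, and this list does not depend on $k$. Below we perform a fixed number of operations which are linear in these entries, and we use finitely many seminorms. So one value of $s$ in \eqref{taylor} serves for all $k$. We take $k_0\ge s+11$.

\subsection{Symmetrization.}\label{symm}

Let $\cM=1+\Op\big((\lambda_h/(a|\xi|))^{1/2}-1\big)$. The symbol is real and even in $\xi$, so we may take $\cM$ to preserve real functions. Both $\cM$ and $\cM^{-1}$ are coefficients of order $0$, equal to $1$ at the origin. Define
\[
w=\gamma^{1/2}\zeta+{\rm i}\,\cM g^{1/2}\chi,\qquad\om=(g\gamma)^{1/2}.
\]
Then $\|w\|_{L^2}$ is comparable to $\ve$. The two operators
\[
\gamma^{1/2}\tilde Gg^{-1/2}\cM^{-1},\qquad\cM g^{1/2}\tilde a\gamma^{-1/2}
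\]
have the same principal symbol $(a\lambda_h)^{1/2}$, and both equal $\om$ at the origin. Let $\tilde\om$ be the symmetric part of the first. Each of the two differs from $\tilde\om$ by a small coefficient of order $-1/2$. The commutators with $V\cdot\na$, the term $\pa_t\cM$ and the harmless blocks all produce small coefficients of order $0$. Thus \eqref{Usystem} becomes
\begin{equation}\label{wsystem}
\pa_tw+V\cdot\na w+{\rm i}\tilde\om w=\cA_1w+\cB_1\bar w+\cR_1(u,u)+O_{L^2}(\ve^3+|F|_k).
\end{equation}
Here $\tilde\om$ is scalar, real and symmetric, $\cA_1$ and $\cB_1$ are matrices of small coefficients of order $0$, and $\cR_1:\cH^{k-2}\times\cH^{k-2}\to H^2$ is bounded.

\subsection{The cubic terms.}

We write $\equiv$ for equality up to $O(\ve^4+\ve|F|_k)$ and time derivatives of quantities which are $O(\ve^3)$. Let $u'=\Pi u$. By Lemma \ref{elliptic}(a),
\begin{equation}\label{uprime}
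\pa_tu'=Lu'+O_{\cH^{k-2}}(\ve^2+|F|_k).
\end{equation}
From \eqref{wsystem} and \eqref{taylor} we obtain
\begin{equation}\label{first}
\frac d{dt}\|w\|^2_{L^2}\equiv\re\big[\langle\cA(u')w,w\rangle+\langle\cB(u')\bar w,w\rangle+2\langle\cR_1(u',u'),w\rangle\big],
\end{equation}
where $\cA$ and $\cB$ are coefficients of order $0$ which are linear in $u'$. We now lower their order, by one half at a time.

Suppose that $\cA$ is linear in $u'$ and has order $m\le0$. Put $\cA_*=\cA(L^{-1}u')$ and differentiate $\langle\cA_*w,w\rangle$ using \eqref{wsystem} and \eqref{uprime}. The transport term produces the operator $[V\cdot\na,\cA_*]+(\dv V)\cA_*$, and $\tilde\om-\om$ produces ${\rm i}[\tilde\om-\om,\cA_*]$. Both have order at most $0$, and norm $O(\ve^2+\ve|F|_k)$ on $L^2$. The right side of \eqref{wsystem} is $O(\ve^2+|F|_k)$ in $L^2$. Therefore
\[
0\equiv\frac d{dt}\langle\cA_*w,w\rangle\equiv\langle\cA(u')w,w\rangle+\langle{\rm i}[\om,\cA_*]w,w\rangle .
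\]
So $\cA$ may be replaced by $-{\rm i}[\om,\cA_*]$, which is linear in $u'$ and has order $m-\frac12$.

Suppose next that $\cB$ is linear in $u'$ and has order $m\le0$. Put $\cB_*=(2{\rm i}\om)^{-1}\cB$, which has order $m-\frac12$. The transport term is handled as before. The products of $\cB_*$ with $\tilde\om-\om$ have order at most $0$, so they need no cancellation. Hence
\[
0\equiv\frac d{dt}\langle\cB_*(u')\bar w,w\rangle\equiv\big\langle\big(\cB(u')+{\rm i}[\cB_*(u'),\om]+\cB_*(Lu')\big)\bar w,w\big\rangle ,
\]
and $\cB$ too may be replaced by a linear coefficient of order $m-\frac12$.

After eight steps, \eqref{first} holds with $\cA$ and $\cB$ of order $-4$. We may then replace $w$ by its linear part $(\gamma^{1/2}Z^\alpha\Pi h+{\rm i}g^{1/2}Z^\alpha\Pi\psi)_\alpha$, since the difference is $O(\ve^2+\ve|F|_k)$ in $H^{-2}$. The result is
\[
\frac d{dt}\|w\|_{L^2}^2\equiv\cC(u'),
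\]
where $\cC$ is a bounded cubic form on $\Pi\cH^{k-2}$.

This relation also holds for every rotation of $(u,F)$. Averaging over $SO(3)$ makes $\cC$ invariant, and replaces $\|w\|_{L^2}^2$ by another quantity comparable to $\ve^2$. By Lemma \ref{homological} and \eqref{uprime} we then have $\cC(u')\equiv\frac d{dt}\tilde\cC(u')\equiv0$. We have thus found a function $\mathcal E(t)$, comparable to $\ve^2$, with $|\dot{\mathcal E}|\lesssim\ve^4+\ve|F|_k$. Integrating the resulting inequality for $\mathcal E^{1/2}$ proves Theorem \ref{energy}. \qed

\section{Estimates for the orbit.}

We return to the two bodies, and assume until section \ref{infinity} that $r_0$ is finite. Fix $k=k_0$ and $d=\frac14\min(1,q-1)$. Constants may depend on $q$ and on an upper bound for $e$, but not on $\mu,\varrho,r_0$.

\subsection{The coupled system.}\label{coupled}

Each body satisfies \eqref{system} in its own frame. For the second we use the unit of length $\varrho$ and the unit of time
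\[
\tau=(\varrho^3/\mu)^{1/2}\le\mu^{5/2}.
\]
Let $\ve_1,\ve_2$ be the sizes of the two solutions in these units. Before rescaling, the external potential of body $j$ is
\[
F^j(t,X)=\phi^{i}(t,x_j+X)-\phi^{i}(t,x_j)-X\cdot\frac1{|\Om^j_t|}\int_{\Om^j_t}\na\phi^{i},\qquad i\ne j.
\]
The system is closed by $\ddot x=-M|\Om_t^2|^{-1}\int_{\Om_t^2}\na\phi^1$. From now on $u=(h,\psi)$ refers to the first body.

Let $A=\dot x\times J-M\hat x$ be the Runge--Lenz vector. Choose the axes so that at time $t_0$ the vectors $J$ and $A$ point in the same directions as the corresponding vectors $J_\Gamma$ and $A_\Gamma$ of the parabola. Let $f$ be the angle from $A$ to $x$, continued from a value in $(-\pi,0)$. The Kepler identities
\begin{equation}\label{kepler}
|A|^2=M^2+2E|J|^2,\qquad r=\frac{|J|^2}{M+|A|\cos f},\qquad\dot r=\frac{|A|}{|J|}\sin f
\end{equation}
are algebraic, so they hold along any motion. Finally put
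\[
\nu(t)=\int_{t_0}^tr^{-3}ds .
\]

\begin{proposition}\label{apriori}
There is $c_*>0$ such that, for small $\mu$, the solution stays smooth as long as
\begin{equation}\label{condition}
\mu(1+\nu)^2\le c_*\qquad\mbox{and}\qquad\mu^2\int_{t_0}^t\nu^2ds\le c_* .
\end{equation}
During that time $r\ge1+3d$, and
\begin{gather}
\ve_1\lesssim\mu\nu,\qquad\ve_2\lesssim\tau\nu,\qquad\Xi:=\ddot x+Mx/r^3=O\big(\mu(1+\nu)r^{-4}\big),\label{sizes}\\
|E|+|J-J_\Gamma|+|A-A_\Gamma|\lesssim\mu(1+\nu)^2,\qquad\dot f=\frac{|J|}{r^2}\big(1+O(\mu(1+\nu))\big).\label{elements}
\end{gather}
\end{proposition}

\begin{proof}
We argue by continuity, assuming that $r\ge1+2d$, $|\dot x|\le2$, $\ve_1\le\mu^{1/2}$ and $\ve_2\le\tau/\mu$. Then all fluid particles have bounded relative velocities, and the distance between the bodies is comparable to $r$. The potential $F^j$ does not change when an affine function is added to $\phi^i$, so it is controlled by derivatives of $\phi^i$ of order two and higher. In the units of the respective bodies this gives
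\[
|F^1|_k\lesssim\mu r^{-3},\qquad|F^2|_k\lesssim\tau^2r^{-3}.
\]
Theorem \ref{energy} and Gronwall's inequality yield
\[
\ve_1\le C\mu\nu\exp\Big(C\int_{t_0}^t\ve_1^2\Big),\qquad\ve_2\le C\tau\nu\exp\Big(\frac C\tau\int_{t_0}^t\ve_2^2\Big).
\]
Since $\tau\le\mu^2$, the second condition in \eqref{condition} keeps both exponentials below $2$ if $c_*$ is small. This proves the first two bounds in \eqref{sizes}.

For $|X|\ge1+2d$, expand $\tilde\phi(t,X)=\phi^1(t,x_1+X)+1/|X|$ in multipoles. The terms $l=0,1$ vanish by \eqref{constraints}, so
\begin{equation}\label{multipole}
\tilde\phi(t,X)=-\frac3{4\pi}\sum_{l\ge2}|X|^{-l-1}\int P_l(\hat X\cdot y)\,\frac{(1+h)^{l+3}-1}{l+3}\,dy .
\end{equation}
The series converges geometrically, and $|\na\tilde\phi|\lesssim\ve_1|X|^{-4}$. Taylor expansion about the center of mass of the second body gives
\begin{equation}\label{Xi}
\Xi=-M\na\tilde\phi(t,x)+O(\varrho^2r^{-4}),
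\end{equation}
which completes \eqref{sizes}.

It follows that $|\dot E|+|\dot J|+|\dot A|\lesssim r|\Xi|\lesssim\mu(1+\nu)\dot\nu$. Integration gives the first part of \eqref{elements}. The second part follows from $\dot f=|J|r^{-2}+O(|\dot J|+|\dot A|)$. Finally $r\ge|J|^2/(M+|A|)=q-O(c_*)$ and $|\dot x|^2=2E+2M/r<3$. So for small $c_*$ all four assumptions are improved, and Lemma \ref{local} continues the solution.
\end{proof}

In particular $f$ is strictly increasing. By \eqref{kepler}, $t_n$ is the time at which $f=2\pi(n-1)$, and $r$ has exactly one maximum between consecutive minima. We will often use the consequence
\begin{equation}\label{clock}
r^{-2}dt\lesssim df .
\end{equation}

\subsection{The tide.}

Define
\[
\cK(t,X,X')=\sum_{l\ge2}\frac{3l}{2l+1}\,\cos(\om_lt)\,\frac{P_l(\hat X\cdot\hat X')}{|X|^{l+1}|X'|^{l+1}}.
\]
For $|X|,|X'|\ge1+2d$, this function and its first derivatives are $O(|X|^{-3}|X'|^{-3})$.

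\begin{lemma}\label{tide}
Assume \eqref{condition}, and let $\delta_0(t)=\mu(1+\nu)+\mu^2\int_{t_0}^t\nu^2$. There is a function $E_1(t)=O(\mu\nu r^{-3})$ such that
\[
\frac d{dt}(E+E_1)=-\mu\int_{t_0}^t\cK\big(t-s,x(t),x(s)\big)\,ds+O\big(\mu(1+\nu)\,\delta_0\,r^{-4}\big).
\]
\end{lemma}

\begin{proof}
Near the first body, $\phi^2(t,x_1+X)=-\mu|x-X|^{-1}+O(\mu\varrho^2r^{-3})$, with all derivatives. Let $Q$ be the quadratic part of $\Pi\cY$, regarded as a map $\Pi\cH^4\to\Pi\cH^2$, and let $\tilde Q$ be given by Lemma \ref{homological}. Then
\begin{align*}
(\pa_t-L)\big(u'-\tilde Q(u')\big)={}&\Big(0,\ \mu\sum_{l\ge2}r^{-l-1}P_l(y\cdot\hat x)\Big)\\
&+O_{\cH^2}\big(\ve_1^3+\mu r^{-3}(\ve_1+\varrho^2)\big).
\end{align*}
By Duhamel's formula and \eqref{sizes}, $\Pi h=\sum_{l\ge2}h_l+O_{L^\infty}(\mu\nu\delta_0)$, where
\[
h_l(t,y)=\frac{\mu l}{\om_l}\int_{t_0}^t\sin\om_l(t-s)\;r(s)^{-l-1}P_l\big(y\cdot\hat x(s)\big)\,ds .
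\]
Put $\phi^\lin(t,X)=-\sum_{l\ge2}\frac3{2l+1}|X|^{-l-1}h_l(t,\hat X)$. From \eqref{multipole} and $\ve_1^2\lesssim\mu\nu\delta_0$ we get $|\na(\tilde\phi-\phi^\lin)|\lesssim\mu\nu\delta_0|X|^{-4}$. Hence, by \eqref{Xi},
\[
\dot E=\dot x\cdot\Xi=-\dot x\cdot\na\phi^\lin(t,x)+O\big(\mu(1+\nu)\delta_0r^{-4}\big).
\]
Take $E_1=\phi^\lin(t,x(t))$, and observe that
\[
\pa_t\phi^\lin(t,X)=-\mu\int_{t_0}^t\cK(t-s,X,x(s))\,ds.\qedhere
\]
\end{proof}

\subsection{One revolution.}

The effect of one passage on another, a time $t$ later, is described by
\begin{equation}\label{K}
K(t)=\iint\cK\big(t+s-s',\Gamma(s),\Gamma(s')\big)\,ds\,ds'=\sum_{l\ge2}\kappa_l\cos\om_lt .
\end{equation}
The second equality is proved in Lemma \ref{Klemma}. Note that $K(0)=2e_*$.

Fix $0<\beta<3/8$, and put $N=\lfloor\mu^{-\beta}\rfloor$, $\theta=\min(\frac1{16},\frac12-\frac43\beta)$ and $R=\mu^{-\theta}$. Then
\begin{equation}\label{parameters}
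\mu N^2\le\mu^{1/4}\le R^{-4},\qquad NR\le\mu^{-1/2},\qquad N^4\mu^{3/2}\le R^{-3}.
\end{equation}
Let $b_0=-e$. As far as the times $t_n$ exist, define $b_n$ and $b_n^*$ by
\begin{equation}\label{bn}
t_{n+1}-t_n=\frac{2\pi}{(2\mu b_n)^{3/2}},\qquad b_n^*=b_{n-1}+e_*+\sum_{j<n}K(t_n-t_j).
\end{equation}
Thus $b_n^*$ is known at time $t_n$, while $b_n$ determines $t_{n+1}$.

\begin{proposition}\label{return}
Let $c_0>0$ and let $\mu$ be small. The solution exists beyond $t_1$. Suppose that $n\le N$, that the solution exists up to $t_n$, and that $b_j^*\ge c_0j^2$ for $1\le j\le n$. Then it exists beyond $t_{n+1}$, with \eqref{condition} satisfied, and
\[
b_n=b_n^*+O(n/R),\qquad b_n\lesssim n^2,\qquad\max_{[t_n,t_{n+1}]}r=\frac{1+o(1)}{\mu b_n},
\]
uniformly in $n$.
\end{proposition}

\begin{proof}
We call the time interval around $t_n$ on which $r\le R$ the $n$th {\it visit}. We argue by induction on $n$, and prove also that
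\begin{equation}\label{entry}
E=-\mu b_{n-1}+O(n\mu/R)\quad\mbox{at the start of the $n$th visit.}
\end{equation}

{\it The approach.} Before $t_1$ the distance decreases, so \eqref{clock} gives $\nu\lesssim1/r$ and $\int\nu^2dt\lesssim1$. Hence \eqref{condition} holds. The time $t_1$ is reached because $\dot f\gtrsim r_0^{-2}$. By \eqref{sizes} and \eqref{clock},
\begin{equation}\label{approach}
|E-\mu e|\lesssim\mu r^{-2},\qquad|J-J(t_0)|\lesssim\mu/r\qquad\mbox{for }t\le t_1 .
\end{equation}
This proves \eqref{entry} for $n=1$.

{\it The $n$th visit.} By \eqref{clock}, a visit lasts a time $O(R^2)$, and $\nu\lesssim n$ while $f\le2\pi n$. The earlier revolutions satisfy $t_{j+1}-t_j\lesssim\mu^{-3/2}j^{-3}$. Therefore
\begin{equation}\label{budget}
\mu(1+\nu)^2\lesssim\mu^{1/4},\qquad\mu^2\int_{t_0}^t\nu^2\lesssim\mu^{1/2}\sum_{j\le N}\frac1j\lesssim\mu^{1/4}
\end{equation}
as long as $f\le2\pi n$ and $t-t_n\lesssim\mu^{-3/2}n^{-3}$. In that range, which includes the whole visit, \eqref{condition} holds and $\delta_0\lesssim\mu^{1/4}$.

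By \eqref{kepler} and \eqref{elements}, during a visit $r$ and $dt/df$ agree, as functions of $f$, with the same quantities for $\Gamma$ up to a factor $1+O(R\mu^{1/4})$. Hence, during the $j$th visit, $j\le n$,
\[
x(t)=\Gamma(t-t_j)+O(R^3\mu^{1/4})=\Gamma(t-t_j)+O(1/R).
\]
Now integrate Lemma \ref{tide} over the $n$th visit. The error term and the boundary values of $E_1$ contribute $O(n\mu/R)$. The times $s$ with $r(s)\ge R$ contribute $O(n\mu/R)$ too, by \eqref{clock}. For $s$ in the $j$th visit, we replace both arcs by the full parabola, at a cost $O(\mu/R)$. This gives $-\mu K(t_n-t_j)$ for $j<n$. For $j=n$ it gives $-\mu K(0)/2$, because $\cK(t,X,X')=\cK(-t,X',X)$. With \eqref{entry} we conclude that
\begin{equation}\label{exit}
E=-\mu b_n^*+O(n\mu/R)
\end{equation}
at the end of the visit. The hypothesis on $b_n^*$ itself has not yet been used. By \eqref{elements}, $b_n^*\lesssim n^2$.

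{\it The excursion.} Until the next visit we have $\int|\Xi|\,dt\lesssim n\mu R^{-2}$, so \eqref{exit} persists. Thus $E<0$, and $|E|$ is comparable to $\mu n^2$. Define the eccentric anomaly $z\in(0,2\pi)$ and the mean anomaly $\ell$ by
\[
|A|\cos z=M+2Er,\qquad|A|\sin z=(x\cdot\dot x)\sqrt{-2E},\qquad\ell=z-\frac{|A|}M\sin z .
\]
Along a Kepler motion, $\dot\ell=(-2E)^{3/2}/M$. Since $r\lesssim|E|^{-1}$ and $r|\dot x|^2\le2M$, the derivatives of $|A|\cos z$ and $|A|\sin z$ with respect to $\dot x$ are $O(|E|^{-1/2})$. As $|A|$ is close to $1$, the same holds for $\ell$. Consequently
\[
\dot\ell=(2\mu b_n^*)^{3/2}\Big(1+O\Big(\frac1{nR}\Big)\Big)+O\big(|E|^{-1/2}|\Xi|\big),
\]
and the last term has integral $O(\mu^{1/2})$. Since $0<\ell<2\pi$, the excursion cannot last longer than $C\mu^{-3/2}n^{-3}$. So \eqref{budget} remains valid, and the solution reaches the next visit and passes $t_{n+1}$.

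On the osculating ellipse, the time from the pericenter to the distance $R$ is $O(R^2)$. Hence at the two ends of the excursion, $\ell$ is within $O(R^2(\mu n^2)^{3/2})$ of $0$ and of $2\pi$. By \eqref{parameters}, both this error and $\mu^{1/2}$ are $O(1/(nR))$. Adding the two half visits, we obtain
\[
t_{n+1}-t_n=\frac{2\pi}{(2\mu b_n^*)^{3/2}}\Big(1+O\Big(\frac1{nR}\Big)\Big),
\]
that is, $b_n=b_n^*+O(n/R)$.

To see that the constants do not grow with $n$, repeat the last computation with the actual value of $-E$ at the end of the $n$th visit in place of $\mu b_n^*$. It shows that $E=-\mu b_n+O(n\mu/R)$ throughout the excursion, with a constant which does not involve the one in \eqref{entry}. This proves \eqref{entry} for $n+1$. Finally, at the maximum of $r$, \eqref{kepler} gives $r=(M+|A|)/(2|E|)=(1+o(1))/(\mu b_n)$.
\end{proof}

\section{Capture.}

We can now prove Theorem \ref{main}. The inequality $0<e_*<\infty$ is in Lemma \ref{Klemma}. The last sentence of the theorem follows from \eqref{sizes}, \eqref{elements} and the estimate for $a$ in section \ref{diff}. We translate time so that $t_1=0$.

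\subsection{The first return.}

We have $b_1^*=e_*-e$. If $e<e_*$, Proposition \ref{return} with $n=1$ is statement (a).

If $e>e_*$, then \eqref{exit} gives $E=\mu(e-e_*+O(1/R))>0$ from the end of the first visit on. While $E>0$ we have $|A|>M$, so by \eqref{kepler} the angle $f$ cannot reach $\pi$. Hence $r$ increases and $\nu$ stays bounded. Condition \eqref{condition} then holds for a time $c\mu^{-2}$. This proves (b).

\subsection{Many returns.}\label{many}

For (c) we arrange that each passage occurs nearly in phase with the oscillation left by the earlier ones. The times $t_n$ are continuous functions of $e$ where they exist, by Lemma \ref{local} and $\dot f>0$. No further regularity in $e$ will be needed.

Since $K''(0)<0$, we can fix $\sigma>0$ with $K(\sigma)>\frac32e_*$ and $K'(\sigma)\ne0$. For a small $\eta>0$, independent of $\mu$, let
\[
\mathcal P=\Big\{t\in\R:\ \sum_l\kappa_l(1+\om_l)\,|e^{{\rm i}\om_lt}-1|\le\eta\Big\}.
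\]
Put $\sigma_n=0$ for odd $n$ and $\sigma_n=\sigma$ for even $n$. An {\it $n$-window} is an interval $t+\sigma_n+[0,\eta]$ with $t\in\mathcal P$. By Lemma \ref{Klemma}, every interval of some length $C_\eta$ contains an $n$-window. If $t$ lies in an $n$-window and $t'$ in a $j$-window, then
\begin{equation}\label{windows}
K(t-t')=K(\sigma_n-\sigma_j)+O(\eta)\ge e_*,\qquad K'(t-t')=K'(\sigma_n-\sigma_j)+O(\eta).
\end{equation}

\begin{lemma}\label{nested}
Let $\eta$ be small, $C_1$ large, and then $\mu$ small. There are closed intervals $I\supset I_2\supset\dots\supset I_{N+1}$, and $n$-windows $W_n$ with $W_1=[0,\eta]$, such that for $2\le n\le N+1$:
\begin{enumerate}
\item[(i)] for $e\in I_n$ the solution exists beyond $t_n$, and $t_j\in W_j$ for $j\le n$;
\item[(ii)] $t_n$ maps $I_n$ onto $W_n$;
\item[(iii)] for $j<n$, the oscillation of $t_j$ on $I_n$ is at most $C_1j^\theta/R$.
\end{enumerate}
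Moreover, for $e\in I_{N+1}$ and $j\le N$ we have $b_j^*\ge c_0j^2$, with $c_0>0$ independent of $\mu$.
\end{lemma}

\begin{proof}
Let $c_0=\frac14(e_*-\max I)$. On $I$ we have $b_1=e_*-e+O(1/R)$. So $t_2$ ranges over an interval of length at least $c\mu^{-3/2}$, which contains a $2$-window $W_2$. By continuity, some closed subinterval $I_2$ is mapped onto $W_2$. Since $t_1=0$, the three properties hold for $n=2$.

Suppose that they hold for some $n\le N$. By \eqref{windows}, $b_j^*\ge b_{j-1}+je_*$ for $j\le n$. Applying Proposition \ref{return} successively gives $b_j^*,b_j\ge c_0j^2$ for $j\le n$. Hence $t_{n+1}$ exists on $I_n$.

Let $\delta$ denote the difference between the values of a quantity at two points of $I_n$. By \eqref{bn}, \eqref{parameters} and $b_j\lesssim j^2$,
\begin{equation}\label{stretch}
|\delta b_j|\lesssim j^5\mu^{3/2}\,|\delta(t_{j+1}-t_j)|\le jR^{-3}\,|\delta(t_{j+1}-t_j)| .
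\end{equation}
In particular $\delta b_{n-1}=O(nR^{-3})$, by (i). Proposition \ref{return} and the mean value theorem now give
\[
\delta b_n=\sum_{j<n}K'(\xi_j)\,(\delta t_n-\delta t_j)+O(n/R),\qquad\xi_j\in W_n-W_j .
\]
There are $\lfloor n/2\rfloor$ indices $j<n$ of parity opposite to $n$. For these, $K'(\xi_j)=(-1)^nK'(\sigma)+O(\eta)$, and for the others $K'(\xi_j)=O(\eta)$. So $\Sigma=\sum_jK'(\xi_j)$ has absolute value comparable to $n$. The indices of opposite parity have mean at most $2n/3$, so by concavity the mean of $j^\theta$ over them is at most $(2/3)^\theta n^\theta$. Dividing by $\Sigma$ and using (iii), we obtain
\begin{equation}\label{pin}
\Big|\delta t_n-\frac{\delta b_n}\Sigma\Big|\le\big((2/3)^\theta+C\eta\big)\frac{C_1n^\theta}R+\frac CR ,
\end{equation}
with $C$ independent of $\eta$ and $C_1$. We choose $\eta$ so that $(2/3)^\theta+C\eta<1$. The right side of \eqref{pin} tends to $0$ with $\mu$, since $N^\theta/R\le\mu^{\theta(1-\beta)}$.

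First take two points of $I_n$ at which $t_n$ equals the two endpoints of $W_n$. Then $|\delta t_n|=\eta$, and \eqref{pin} gives $|\delta b_n|\gtrsim n\eta$. By \eqref{stretch}, $t_{n+1}$ ranges over an interval of length at least $c\eta R^3-\eta>C_\eta$. This interval contains an $(n+1)$-window $W_{n+1}$. Choose a closed interval $I_{n+1}\subset I_n$ which $t_{n+1}$ maps onto $W_{n+1}$. This gives (i) and (ii).

Next take any two points of $I_{n+1}$. Then $\delta b_n=O(nR^{-3})$ by \eqref{stretch}. So \eqref{pin} gives $|\delta t_n|\le C_1n^\theta/R$ if $C_1$ is large enough, independently of $n$ and $\mu$. This is (iii).
\end{proof}

For every $e\in I_{N+1}$, Proposition \ref{return} now gives statement (c).

\subsection{Arrival from infinity.}\label{infinity}

Fix $\mu$ and $\varrho$, and take the solutions above for a sequence $r_0\to\infty$. In case (c) the value of $e$ depends on $r_0$, and we pass to a subsequence along which it converges in $I$. Since $t_1=0$ and $|\dot x|\le2$, we have $t_0\to-\infty$. The final times are bounded independently of $r_0$.

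Before $t_1$, \eqref{clock} gives $|t|\lesssim r(t)^2$. By \eqref{approach}, $\dot r^2\ge1/r$ when $r$ is large. Hence
\[
\nu(t)\lesssim1/r(t),\qquad\int_{t_0}^t\nu^2ds\lesssim r(t)^{-1/2}.
\]
Let $k'\ge k_0$. The argument of Proposition \ref{apriori}, with $k'$ in place of $k$, shows that the norms of order $k'$ of both bodies are at most $C_{k'}/r(t)$ for $t\le-C_{k'}$, uniformly in $r_0$. On the remaining bounded time interval they are bounded by Lemma \ref{local}.

A subsequence therefore converges in $C^\infty$ on compact time intervals. By these bounds and \eqref{approach}, the limit is an encounter with $r_0=\infty$. The estimates in (a), (b) and (c) are uniform in $r_0$, and $\dot f$ is bounded below on compact time intervals, so they pass to the limit. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Properties of $K$.}

\begin{lemma}\label{Klemma}
The identity \eqref{K} holds, $0\le\kappa_l\lesssim q^{-2l}$, and $\kappa_2>0$. For each $\eta>0$, the set $\mathcal P$ meets every sufficiently long interval.
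\end{lemma}

\begin{proof}
The point $\Gamma(-s)$ is the mirror image of $\Gamma(s)$. So the integral in \eqref{kappa} vanishes if the cosine is replaced by a sine, and \eqref{K} follows. The upper bound holds because $|P_l|\le1$, $|\Gamma|\ge q$ and $|\Gamma|^{-3}$ is integrable. By the addition theorem for spherical harmonics,
\[
\kappa_l=\frac{12\pi l}{(2l+1)^2}\sum_{|m|\le l}\Big|\int e^{{\rm i}\om_ls}\,|\Gamma|^{-l-1}\,Y_{lm}(\hat\Gamma)\,ds\Big|^2\ge0 .
\]

On the equator $Y_{20}$ is a nonzero constant. To prove $\kappa_2>0$ it is therefore enough to show that the Fourier transform of $|\Gamma|^{-3}$ has no zeros. With $z=\sqrt{2q^3}\,|\lambda|$ we have
\[
\int\frac{e^{{\rm i}\lambda s}}{|\Gamma(s)|}\,ds=\sqrt{2q}\int\cos\big(z(\xi+\xi^3/3)\big)\,d\xi=2\pi\sqrt{2q}\;z^{-1/3}{\rm Ai}(z^{2/3}).
\]
The Airy function is positive on the positive axis, so this is a positive function of $\lambda$ in $L^1\cap L^2$. The transform of $|\Gamma|^{-3}$ is a positive multiple of its threefold convolution, and so it is positive everywhere.

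For the last statement, choose $l_0$ so that the terms with $l>l_0$ in the definition of $\mathcal P$ add up to less than $\eta/2$ for all $t$. The linear flow $(e^{{\rm i}\om_lt})_{l\le l_0}$ on a torus returns to any neighborhood of its starting point with bounded gaps.
\end{proof}

\section{Local existence.}

Local well-posedness for problems of this type is well known \cite{Wu,La,Li,CS}. We indicate how the form needed here follows from sections \ref{diff} and \ref{symm}.

\begin{lemma}\label{local}
Consider \eqref{system} with $F=0$, or the coupled system of section \ref{coupled}. Smooth data for which $\ve_j+|F^j|_k$ is small, and $r>1+2d$, determine a unique smooth solution. It can be continued as long as these quantities stay small and $r\ge1+2d$. On bounded time intervals, all its Sobolev norms are bounded in terms of those of the data, and it depends continuously on the data in $C^\infty$.
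\end{lemma}

\begin{proof}
The operators in \eqref{wsystem} are defined and bounded as soon as $u$ and $F$ are small in a fixed norm. So we may repeat the derivation with any $k'\ge k$ in place of $k$. We do not use \eqref{constraints}, and we leave the finite rank terms on the right side. That side is then bounded in $L^2$ by $C(1+\|w\|_{L^2})$, where $C$ depends on $\|u\|_{H^{k'-1}}$ and $|F|_{k'}$. Since the bodies are separated, $|F^j|_{k'}$ is bounded for every $k'$ in terms of low norms. Thus for each body
\[
\frac d{dt}\big(\|w\|_{L^2}^2+\|u\|_{L^2}^2\big)\le C\big(1+\|w\|_{L^2}^2+\|u\|_{L^2}^2\big).
\]
Induction on $k'$ bounds all norms on bounded time intervals.

For existence, add $\epsilon\Delta u$ to the right side of \eqref{system}. By Lemma \ref{elliptic}(a) the new system is semilinear parabolic, so it has smooth local solutions. In \eqref{wsystem} the additional term is $\epsilon\Delta w$, plus $\epsilon$ times an operator of order $3/2$ applied to $(w,\bar w)$. By interpolation, its contribution to the derivative of $\|w\|^2_{L^2}$ is at most $C\epsilon\|w\|_{L^2}^2$. The time derivatives of the coefficients involve a fixed number of further derivatives of $u$, which we allow for in the choice of $k_0$. The bounds above therefore hold on a time interval independent of $\epsilon$, and we let $\epsilon\to0$. The same bounds give the continuation statement.

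The difference $\delta u$ of two smooth solutions solves the linearized equations with an error $O(\|\delta u\|_{H^4}^2)$. By interpolation with the bounded $H^8$ norm, this error is $O(\|\delta u\|_{L^2})$. The difference of the potentials $F^j$ is bounded in every $C^m$ by $|\delta x|$ and the $L^2$ norms of the differences of the two surfaces. Lemma \ref{linear} and the symmetrization of section \ref{symm} then give Gronwall's inequality for the sum of $|\delta x|$, $|\delta\dot x|$ and the norms $\|T\delta u\|_{\cH^0}$ of the two bodies. This proves uniqueness. Continuity in $C^\infty$ follows by interpolation.
\end{proof}

\end{document}
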